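\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maingeneral}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\LE}{\mathsf{LE}}

\begin{document}
\title{Random walks with local memory beyond the martingale case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an annealed invariance principle on $\Z^d$, $d\ge5$, for every random walk with local memory whose local chain is irreducible and has a symmetric stationary law. The initial environment is the wired spanning forest, oriented either toward the walker or toward infinity. The walk need not be a martingale, and its updates need not be random: the rotor walk has the same Brownian limit as simple random walk. For martingale walks we prove a quenched invariance principle without ellipticity in all dimensions, and from every initial environment in the plane.
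\end{abstract}
\maketitle

\section{A deterministic walker with a Brownian limit}

Sample the wired uniform spanning forest of $\Z^5$, and draw at each site an arrow along the first edge of its path to infinity. Put the ten lattice directions in a cyclic order and release a walker at the origin. Whenever the walker stands on a site, it turns the arrow there to the next direction and follows it. No coin is tossed after time zero. We will see (Theorem~\ref{thm:main}) that this walk has the same scaling limit as simple random walk, with the same diffusion constant.

This is the \emph{rotor walk}. If the arrows, or \emph{rotors}, are instead updated by a Markov chain, one obtains the \emph{random walks with local memory} (RWLM) of Chan, Greco, Levine and Li~\cite{CGLL}. Their main theorem is a quenched invariance principle for walks that are martingales and start in an ergodic environment that is stationary as seen from the walker. They construct such an environment from the wired spanning forest when the walk is \emph{elliptic}, meaning that every update has positive probability. This paper removes the martingale assumption in dimensions $d\ge5$ (for the annealed law), the ellipticity assumption in all dimensions, and the assumption on the environment in dimensions $d\le2$.

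\subsection{Main results}

Let $S\subset\Z^d\setminus\{o\}$ be a finite symmetric generating set, where $o$ is the origin. Each site carries a rotor in $S$. The walker starts at $o$, updates the rotor at its location by a stochastic matrix $p$ on $S$, and takes the new rotor as its step. We always assume that
\begin{gather}
p\text{ is irreducible};\tag{Irr}\label{Irr}\\
\text{its stationary law $\mu$ satisfies }\mu(s)=\mu(-s).\tag{Sym}\label{Sym}
\end{gather}
Condition \eqref{Sym} is called $c$-stationarity in~\cite{CGLL}. Write $X_n$ for the location at time $n$ and $\Gamma:=\sum_s\mu(s)ss^\top$. The conclusion of each of our theorems is
\begin{equation}\label{IP}
\big(n^{-1/2}X_{\lfloor nt\rfloor}\big)_{t\ge0}\ \Longrightarrow\ (B_t)_{t\ge0}\quad\text{in }D_{\R^d}[0,\infty),\tag{IP}
\end{equation}
where $B$ is a Brownian motion with covariance matrix $\Gamma$.

Give the edge $\{x,x+s\}$ conductance $\mu(s)$. For $d\ge3$, let $\pi_\infty$ be the law of the wired spanning forest oriented toward infinity. Let $\pi$ be the law obtained by reversing the path from $o$ to infinity and giving $o$ an independent rotor of law $\mu$. The measure $\pi$ is the \emph{native environment} of~\cite{CGLL}.

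\begin{theorem}\label{thm:main}
Let $d\ge5$, and consider an RWLM on $\Z^d$ satisfying \eqref{Irr} and \eqref{Sym}. Suppose that the law of the initial rotors is $\pi$ or $\pi_\infty$, or is absolutely continuous with respect to one of them. Then \eqref{IP} holds under the annealed law.
\end{theorem}

The theorem covers the rotor walk with any cyclic order, as well as the $p$-rotor and $p,r$-rotor walks of~\cite{CGLL} whenever they are irreducible. The covariance depends on $p$ only through $\mu$. Averaging over the initial rotors cannot be avoided in this generality, since they determine the whole trajectory of a rotor walk.

We prove Theorem~\ref{thm:main} in \S\ref{sec:CLT}, along the following lines. Under $\pi$, at every time a single infinite path of rotors leads to the walker. We call it the \emph{spine}. Whatever $p$ is, the spine has the law of a loop-erased random walk, and it evolves by erasing the loops of the trajectory. Its \emph{mean} growth in one step is also independent of $p$. The main difficulty is to show that it grows at this rate almost surely, since no ellipticity is available. We do this in \S\ref{sec:speed} by a monotonicity argument. A chaining estimate then shows that the trajectory stays close to the spine.

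Our other two results are quenched. They concern walks satisfying
\begin{equation}\label{Mtgl}
\sum_{v\in S}p(u,v)\,v=0\qquad\text{for all }u\in S.\tag{Mtgl}
\end{equation}

\begin{theorem}\label{thm:mart}
Let $d\ge3$, and consider an RWLM on $\Z^d$ satisfying \eqref{Irr}, \eqref{Sym} and \eqref{Mtgl}. Then \eqref{IP} holds for $\pi$-almost every initial rotor configuration.
\end{theorem}

\begin{theorem}\label{thm:plane}
Let $d\le2$, and consider an RWLM on $\Z^d$ satisfying \eqref{Irr}, \eqref{Sym} and \eqref{Mtgl}. Then \eqref{IP} holds for every initial rotor configuration.
\end{theorem}

Together these show that irreducibility can replace ellipticity in the scaling limit of~\cite{CGLL}. This answers the part of the question in \cite[\S8.2]{CGLL} that concerns scaling limits. For arbitrary environments, \cite[Proposition~1.4]{CGLL} requires all rows of $p$ to have the same covariance, and Theorem~\ref{thm:plane} removes this condition in the plane.

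Theorem~\ref{thm:plane} applies to the horizontal--vertical walk, whose rotor switches axis with probability $q\in(0,1]$ and then receives a fair sign. It therefore proves the conjecture of Chan \cite[Conjecture~8.3]{Cha23} on independent initial labels. (The case $q=0$ of that conjecture is covered by~\cite{BD14}.)

\subsection{Other related work}

\subsubsection{} Priezzhev, Dhar, Dhar and Krishnamurthy~\cite{PDDK} observed that rotor walk started from a uniform spanning tree has the Green function of simple random walk. Povolotsky, Priezzhev and Shcherbakov~\cite{PPS} argued heuristically and numerically, in the plane, that this walk is diffusive. The rigorous results closest to Theorem~\ref{thm:main} for rotor walk are due to Chan~\cite{Cha19,Cha21}. He proved that under $\pi_\infty$ the walk is transient, the Green function identity holds, and the final rotors again have law $\pi_\infty$. We know of no earlier invariance principle for rotor walk on $\Z^d$ with $d\ge2$.

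\subsubsection{} Without \eqref{Mtgl}, the initial environment matters. On $\Z$ the limit can be a perturbed Brownian motion~\cite{HLSH}. On $\Z^2$, Bou-Rabee and Peres~\cite{BP26} proved that the range of clockwise rotor walk with independent uniform rotors has diameter of order $n^{1/3}$. So \eqref{Mtgl} cannot be omitted from Theorem~\ref{thm:plane}.

\subsubsection{} Lawler~\cite{Law80} proved that loop-erased random walk converges to Brownian motion for $d\ge5$, by showing that a positive fraction of the random walk survives erasure. We use his idea in the opposite direction, passing from the loop erasure to the walk. Other borrowed tools are credited where they appear.

\subsubsection{} Theorem~\ref{thm:plane} rests on the sublinear range of planar martingales, which we deduce from the recurrence theorem of Conze~\cite{Con99} and Schmidt~\cite{Sch98}. Quantitative results on the range of a related planar martingale, the balanced excited random walk, are in~\cite{AHR,Qin26}.

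\subsection{Outline}
Section~\ref{sec:stacks} encodes the walk by stacks, and \S\ref{sec:plane} proves Theorem~\ref{thm:plane}. Section~\ref{sec:forest} introduces the spine, and \S\ref{sec:speed} determines its growth rate. Theorems~\ref{thm:main} and~\ref{thm:mart} are proved in \S\ref{sec:CLT} and \S\ref{sec:mart}. Open problems are collected in \S\ref{sec:end}.

\section{Random walks with local memory and their stacks}\label{sec:stacks}

All paths have steps in $S$. A \emph{$\mu$-walk} has independent steps of law $\mu$. The letters $c,C$ denote positive constants that may change from line to line. A \emph{rotor configuration} is a map $\rho:\Z^d\to S$, and the rotor at $x$ \emph{points to} $x+\rho(x)$.

\begin{definition}[Stack walk]
An \emph{array} is a map $\xi:\Z^d\times\Z\to S$. Its \emph{stack} at $x$ is $\xi(x,\cdot)$, and its rotor configuration is $\rho:=\xi(\cdot,0)$. The \emph{stack walk} starts at $X_0=o$ and obeys
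\begin{equation}\label{eq:walk}
\rho_n(x)=\xi(x,u_n(x)),\qquad X_{n+1}=X_n+\rho_{n+1}(X_n),
\end{equation}
where $u_n(x):=\#\{0\le i<n:X_i=x\}$.
\end{definition}

This is a two-sided version of the usual encoding; see~\cite{HP10}. If $x\neq X_n$ has been visited before time $n$, then its rotor points to a site that was visited more recently. Hence:
\begin{equation}\label{Exit}
\text{the rotors $\rho_n$ lead from each visited site to $X_n$ through visited sites.}\tag{Exit}
\end{equation}

\begin{definition}[Stack law]
A \emph{stack law} is a shift-invariant probability measure $\lambda$ on $S^\Z$ with marginal $\mu$, under which every symbol a.s.\ occurs infinitely often in both directions. Let $\lambda_s$ be $\lambda$ conditioned to have $s$ at index $0$. Given a random configuration $\rho$, we form an array by sampling the stacks independently from the laws $\lambda_{\rho(x)}$. The law of this array is denoted $\Pb$ if $\rho\sim\pi$, and $\Pb_\infty$ if $\rho\sim\pi_\infty$.
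\end{definition}

By \eqref{Irr}, the stationary Markov chain with matrix $p$ gives a stack law, and its stack walk is the RWLM. The choice $\lambda=\mu^{\Z}$ gives a $\mu$-walk independent of $\rho$.

\begin{definition}[Recorded path]
Let $\gamma$ be a finite path that leaves each site $x$ exactly $v(x)$ times. It is \emph{recorded} in $\xi$ if, for all $x$, its steps out of $x$ are, in order, $\xi(x,1-v(x)),\dots,\xi(x,0)$. In that case we set $\rho^\gamma(x):=\xi(x,-v(x))$.
\end{definition}

Thus a recorded path is a possible history of the walker, and $\rho^\gamma$ is the configuration at the start of that history. The next lemma is a backward form of the least action principle for rotors; compare~\cite{FL13}.

\begin{lemma}\label{lem:compare}
Let $\gamma,\gamma'$ be recorded in the same array and start at the same site. Let $v,v'$ be their departure counts, and let $D:=\{x:v(x)>v'(x)\}$. Suppose that $\gamma'$ ends either where $\gamma$ ends or outside $D$. If $D\ne\varnothing$, then $\rho^{\gamma'}$ has a cycle inside $D$.
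\end{lemma}

\begin{proof}
Put $N:=\sum_{x\in D}(v(x)-v'(x))$. The number of steps of $\gamma$ that land in $D$ is
\[\sum_{x\in D}v(x)-\one\{\gamma\text{ starts in }D\}+\one\{\gamma\text{ ends in }D\},\]
and likewise for $\gamma'$. So $\gamma$ has at least $N$ more such steps than $\gamma'$. Each step uses one entry of the array, and exactly $N$ entries are used by $\gamma$ but not by $\gamma'$. All of these must therefore land in $D$. They include the entry $(x,-v'(x))$ for every $x\in D$. Hence the rotors $\rho^{\gamma'}$ map the finite set $D$ into itself.
\end{proof}

\section{Martingale walks in the plane}\label{sec:plane}

Write $U_n:=\rho_n(X_n)$, $V_n:=X_{n+1}-X_n$ and $\Gamma_u:=\sum_vp(u,v)vv^\top$. Note that $\sum_u\mu(u)\Gamma_u=\Gamma$. We use three known results.

\begin{itemize}
\item \emph{Martingale CLT} \cite[Theorem~3]{RAS05}. Suppose that a martingale has bounded increments, and that the Ces\`aro averages of their conditional covariance matrices converge in probability to a constant matrix. Then it scales to Brownian motion with that covariance. For an RWLM satisfying \eqref{Mtgl}, these averages are $\frac1n\sum_{i<n}\Gamma_{U_i}$.
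\item \emph{Conze--Schmidt theorem} \cite{Con99,Sch98}. If a walk on $\Z^2$ has stationary ergodic increments and $X_n/\sqrt n$ converges in law to a nondegenerate centered Gaussian, then it a.s.\ returns to its starting point.
\item \emph{Kesten--Spitzer--Whitman theorem} \cite[\S4]{Spi76}. Let $R_n:=\#\{X_0,\dots,X_{n-1}\}$. For a walk on $\Z^d$ with stationary ergodic increments, $R_n/n$ converges a.s.\ to the probability of never returning to the starting point.
\end{itemize}

\begin{lemma}\label{lem:range}
If $d\le2$, every martingale on $\Z^d$ with steps in $S$ satisfies $\E R_n=o(n)$.
\end{lemma}

\begin{proof}
Suppose not. Let $Q_n$ be the average over $0\le k<n$ of the laws of $(V_{k+i})_{i\ge0}$. Along a subsequence, $\E R_n/n\to r>0$ and $Q_n$ converges weakly to a shift-invariant law $Q$. The steps are martingale differences under $Q$, since the identities $\E[V_mf(V_0,\dots,V_{m-1})]=0$ pass to the limit. Counting each site at its last visit before time $n$ gives
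\[R_n\le m+\#\{k<n: X_{k+i}\ne X_k\text{ for }1\le i\le m\}.\]
Letting $n\to\infty$ and then $m\to\infty$, we find that $Q[\text{no return}]\ge r$.

Extend $Q$ to two-sided sequences. Invariant events are a.s.\ determined by $(V_i)_{i<0}$, so the steps remain martingale differences in almost every ergodic component. Consider such a component. If its steps span $\R^2$, the walk returns a.s., by the martingale CLT and the Conze--Schmidt theorem. Otherwise the walk stays on a line and $X_n/n\to0$. Then $R_n/n\to0$, and the walk returns a.s.\ by the Kesten--Spitzer--Whitman theorem. This contradicts $r>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $f(u)$ be a fixed entry of $\Gamma_u-\Gamma$. It has $\mu$-mean zero, so by \eqref{Irr} there is $g:S\to\R$ with $f=g-pg$. (The function $g$ plays the role of the rotor weights in~\cite{HP10,Cha23}.) Then
\[\sum_{i<n}f(U_i)=\sum_{i<n}\big(g(U_i)-g(V_i)\big)+\sum_{i<n}\big(g(V_i)-pg(U_i)\big).\]
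The first sum on the right telescopes over the visits to each site, so its absolute value is at most $2\|g\|_\infty R_n$. The second is a martingale with bounded increments. By Lemma~\ref{lem:range}, $\frac1n\sum_{i<n}\Gamma_{U_i}\to\Gamma$ in $L^1$, and the martingale CLT applies.
\end{proof}

\section{The spine of the wired spanning forest}\label{sec:forest}

\subsection{Known properties of the forest}
The following facts hold for $d\ge3$.

\begin{itemize}
\item[(W1)] \emph{Wilson's method} (\cite[Theorem~5.1]{BLPS}, \cite[\S4]{CGLL}). Take the sites in any order. From each, run an independent $\mu$-walk until it hits the paths already drawn, or forever if it never does. Add its loop erasure, oriented in the direction of travel. The result has law $\pi_\infty$.
\item[(W2)] \emph{Finite approximation} (same references). Contract the complement of a box $W$ to one vertex, and sample a spanning tree with probability proportional to the product of its conductances. As $W\uparrow\Z^d$, this tree converges weakly to $\pi_\infty$ when oriented toward the contracted vertex. When oriented toward $o$, it converges to $\pi$ with the rotor at $o$ omitted.
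\item[(W3)] \emph{One end} \cite{BLPS,LMS08}. Almost surely, no tree of the unoriented forest contains two disjoint infinite paths.
\item[(W4)] \emph{Stationarity.} The translation $\rho\mapsto\rho(\rho(o)+\cdot)$ preserves $\pi$. This is \cite[Theorem~1.1]{CGLL} applied to the identity matrix; that theorem does not require irreducibility.
\end{itemize}

\subsection{Intersections}
From here to the end of \S\ref{sec:CLT}, we assume $d\ge5$ and fix a stack law $\lambda$.

Let $Y,Y'$ be independent $\mu$-walks from $o$, with Green function $G(x):=\sum_n\Pb[Y_n=x]$. The standard bound $\Pb[Y_n=o]\le Cn^{-d/2}$ gives $\sum_xG(x)^2=\sum_n(n+1)\Pb[Y_n=o]<\infty$. Two independent $\mu$-walks started at $x$ and $y$ therefore intersect with probability at most $I(x-y)$, where
\begin{equation}\label{eq:I}
I(x):=\sum_zG(z)G(z-x)\longrightarrow0\qquad(|x|\to\infty).
\end{equation}

We recall the classical argument that $c_0:=\Pb[Y[0,\infty)\cap Y'[1,\infty)=\varnothing]$ is positive. The set of pairs $(i,i')$ with $Y_i=Y'_{i'}$ is a.s.\ finite and nonempty, so it has a maximal element in the coordinatewise order. A given pair is such an element with probability at most $c_0\Pb[Y_i=Y'_{i'}]$. Summing gives $1\le c_0I(o)$.

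Call $t$ a \emph{cut time} of $Y$ if $Y[0,t]\cap Y[t+1,\infty)=\varnothing$. By the ergodic theorem for the two-sided walk, cut times a.s.\ have lower density at least $c_0$. The loop erasure $\LE(Y)$ retains the step from $t$ to $t+1$ at each cut time $t$, and continues from there as $\LE(Y[t+1,\infty))$.

\subsection{The spine}
Consider a configuration $\rho$ with a distinguished site $x$, its \emph{root}, and ignore the rotor at $x$. A site $w$ is a \emph{descendant} of $z$ if the remaining rotors lead from $w$ to $z$ in zero or more steps. Let $\Tc$ be the set of descendants of the root.

\begin{definition}[Admissible configuration]\label{def:adm}
The pair $(\rho,x)$ is \emph{admissible} if:
\begin{itemize}
\item every cycle of $\rho$ passes through $x$;
\item there are distinct sites $\eta(0)=x,\eta(1),\eta(2),\dots$ such that the rotor at $\eta(j+1)$ points to $\eta(j)$ for all $j$, and every other site has finitely many descendants;
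\item $\Tc\ne\Z^d$.
\end{itemize}
The path $\eta$ is the \emph{spine}. It is the only infinite path of rotors that ends at the root.
\end{definition}

Under $\pi$ the pair $(\rho,o)$ is a.s.\ admissible, and $\eta$ has the law of $\LE(Y)$. Indeed, (W1) gives the first condition and the path $\eta$. A site off $\eta$ with infinitely many descendants would contradict (W3). Finally, $\pi[y\in\Tc]\le I(y)\to0$.

\subsection{Redirecting a rotor}
To \emph{redirect} a site $w$ to $s\in S$ is to replace its stack in one of two ways. Either we use an independent sample of $\lambda_s$, or, for a fixed $k$ and on the event $\xi(w,k)=s$, we use $\xi(w,k+\cdot)$. The redirection is \emph{allowed} if $w$ is the root, or if $w$ has finitely many descendants and $w+s$ is not one of them. The next lemma is a version of Hutchcroft's update tolerance~\cite{Hut16}.

\begin{lemma}\label{lem:redirect}
Let $\xi'$ be obtained from $\xi\sim\Pb$ by a fixed redirection. Then for all measurable $A$,
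\[\Pb[\text{the redirection is allowed and }\xi'\in A]\le C\,\Pb[A].\]
\end{lemma}

\begin{proof}
Given $\rho$, the new stack is independent of the other stacks. For either kind of redirection its law is at most $\lambda_s/\min\mu$, by the shift invariance of $\lambda$. So it suffices to prove the inequality for the rotor configurations $\rho,\rho'$. For $w=o$ it is immediate, as $\rho(o)$ is independent of the other rotors.

For $w\ne o$, let $E_r$ be the cylinder event that the descendants of $w$ lie within distance $r$ of $w$ and do not include $w+s$. In a large wired box, the redirection takes a spanning tree in $E_r$, oriented toward $o$, to a spanning tree oriented toward $o$. The preimages of a tree have total weight at most $1/\mu(s)$ times its weight. By (W2), $\pi[E_r\cap\{\rho'\in A\}]\le\pi[A]/\mu(s)$ for cylinder events $A$, and hence for all $A$. Now let $r\to\infty$.
\end{proof}

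Consequently, any fixed finite sequence of redirections, performed on an event where they are all allowed, preserves absolute continuity with respect to $\Pb$.

\subsection{The past of the walker}
Let $\sigma$ replace the stack $\xi(o,\cdot)$ by $\xi(o,1+\cdot)$. Let $\theta\xi:=\xi(\rho(o)+\cdot,\cdot)$, so that $\theta$ moves the root along its rotor without updating it. One step of the stack walk, seen from the walker, is $T:=\theta\sigma$.

\begin{lemma}\label{lem:invertible}
The maps $\theta$ and $T$ preserve $\Pb$ and are invertible up to null sets.
\end{lemma}

\begin{proof}
The stack at $o$ has law $\lambda$ and is independent of the other stacks, so the bijection $\sigma$ preserves $\Pb$. By (W4), so does $\theta$. It remains to show that $\theta$ is injective on admissible arrays, that is, to recover the old root from the rotors and the new root $y$. If there is a cycle, the old root is the predecessor of $y$ on it. If there is none, the old root is the only site pointing to $y$ that is reached from infinitely many sites.
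\end{proof}

For $n<0$, define $X_n$ by $X_{n+1}-X_n=X_1\circ T^n$, and put $u_n(x):=-\#\{n\le i<0:X_i=x\}$. Then \eqref{eq:walk} holds for all $n\in\Z$, and \eqref{Exit} holds with visits at negative times included. Almost surely every $(\rho_n,X_n)$ is admissible. Write $\eta_n$ for its spine and $\Tc_n$ for the descendants of its root, so that $\eta=\eta_0$ and $\Tc=\Tc_0$. Since the old root points to the new one,
\begin{equation}\label{eq:tree}
\Tc_n\subseteq\Tc_{n+1}.
\end{equation}

The spine evolves by loop erasure. If $X_{n+1}\notin\eta_n$, then $\eta_{n+1}$ is $X_{n+1}$ followed by $\eta_n$. If $X_{n+1}=\eta_n(j)$, then $\eta_{n+1}=\eta_n(j+\cdot)$.

\begin{definition}[Height]
The \emph{height} $H_n$ is the integer such that $\eta_n(i+H_n)=\eta(i)$ for all large $i$.
\end{definition}

Thus $H_0=0$, and $H_{n+1}-H_n=H_1\circ T^n$ equals $1$ in the first case above and $-j$ in the second.

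\begin{lemma}\label{lem:past}
Almost surely, each site is visited finitely often at negative times, and each $\eta(j)$ with $j\ge1$ is visited at some negative time. If $-\tau_j$ is the last such time, then $H_{-\tau_j}=-j$. Moreover,
\begin{equation}\label{eq:max}
\tau_j=\max\left\{\text{length of }\gamma\ :\ \begin{array}{l}\gamma\text{ is recorded in $\xi$, runs from $\eta(j)$ to $o$,}\\ \text{and leaves $\eta(j)$ exactly once}\end{array}\right\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A:=\{X_n:n\le0\}$. By \eqref{Exit}, $A\subseteq\Tc\ne\Z^d$. If a site were visited infinitely often at negative times, the walker would use all the negative entries of its stack. Each of its neighbors would then be visited infinitely often, and by induction $A=\Z^d$. This proves the first claim and shows that $A$ is infinite.

By admissibility, only finitely many sites of $\Tc$ are not descendants of $\eta(j)$. So some site of $A$ is a descendant of $\eta(j)$, and $\eta(j)\in A$ by \eqref{Exit}. The last exit from $\eta(j+1)$ leads to $\eta(j)$, so $\tau_{j+1}>\tau_j$. Hence the rotors at $\eta(i)$, $i>j$, do not change between times $-\tau_j$ and $0$. It follows that $\eta_{-\tau_j}=\eta(j+\cdot)$, which gives $H_{-\tau_j}=-j$.

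The path $\gamma':=(X_{-\tau_j},\dots,X_0)$ belongs to the family in \eqref{eq:max}. Every cycle of $\rho^{\gamma'}=\rho_{-\tau_j}$ passes through $\eta(j)$. For any other $\gamma$ in the family, the set $D$ of Lemma~\ref{lem:compare} omits $\eta(j)$ and is therefore empty. So $\gamma$ is no longer than $\gamma'$.
\end{proof}

\section{The spine grows at a universal rate}\label{sec:speed}

This section is devoted to the following law of large numbers.

\begin{proposition}\label{prop:speed}
There is a constant $a\in(0,1]$, depending on $\mu$ but not otherwise on $\lambda$, such that $H_n/n\to a$ as $n\to\pm\infty$, $\Pb$-almost surely.
\end{proposition}

Since $H_1\le1$, the ergodic theorem shows that $H_n/n$ converges as $n\to\pm\infty$ to a common $T$-invariant limit $\alpha\in[-\infty,1]$, with $\E\alpha=\E H_1$. By Lemma~\ref{lem:past},
\begin{equation}\label{eq:alpha}
\alpha=\lim_{j\to\infty}j/\tau_j\in[0,1].
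\end{equation}
We first show that $\alpha$ is constant on the event
\[\Oc:=\{\rho\text{ has no cycle}\}=\{o+\rho(o)\notin\Tc\}.\]
On $\Oc$ the root lies on a bi-infinite path of rotors, and $\theta$ slides it along that path. The event $\Oc$ is $\theta$-invariant, and on it $\theta^{-j}$ is the translation by $\eta(j)$. Also,
\begin{equation}\label{eq:fresh}
\text{on $\Oc$, the site $o$ is not visited at negative times,}
\end{equation}
because otherwise the last exit from $o$ would close a cycle, by \eqref{Exit}.

\begin{lemma}\label{lem:mono}
Almost surely on $\Oc$, we have $\alpha\circ\theta=\alpha$.
\end{lemma}

\begin{proof}
Let $z:=o+\rho(o)$. By \eqref{eq:fresh}, the path $(X_{-\tau_j},\dots,X_0,z)$ is recorded in $\xi$. When the root is moved to $z$, the spine becomes $z,\eta(0),\eta(1),\dots$. Applying \eqref{eq:max} to $\theta\xi$ gives $\tau_{j+1}(\theta\xi)\ge\tau_j(\xi)+1$. By \eqref{eq:alpha}, $\alpha\circ\theta\le\alpha$ on $\Oc$. The two sides have the same integral over $\Oc$, so they are equal.
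\end{proof}

The next lemma is close to the indistinguishability theorem of Hutchcroft and Nachmias~\cite{HN17}; see also~\cite{Hut20} for an approach through Wilson's method. We prove the form we need.

\begin{lemma}\label{lem:erg}
We have $\Pb[\Oc]>0$, and $\theta$ is ergodic for $\Pb[\,\cdot\mid\Oc]$.
\end{lemma}

\begin{proof}
Generate $\eta=\LE(Y)$ first in Wilson's method, and start the second walk at $o+\rho(o)$. This shows that $\Pb[\Oc]\ge c_0$.

Let $f$ be a bounded function of the stacks in a finite set $K$. Put $f_x:=f(\xi(x+\cdot,\cdot))$ and $A_n:=\frac1n\sum_{j=1}^nf_{\eta(j)}$. On $\Oc$ these are the ergodic averages of $f$ under $\theta^{-1}$. Such functions $f$ are dense in $L^1$. So it suffices to find a deterministic subsequence along which $\limsup A_n$ is a.s.\ constant.

Given $\eta$, we can sample $f_x$ by continuing Wilson's method with $\mu$-walks from the sites of $x+K$. Let $\phi(\eta,x)$ be the resulting conditional mean. To sample $f_y$ as well, use a second family of walks from $y+K$. If the two families do not intersect, the second produces the same rotors as it would on its own. Hence
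\[|\operatorname{Cov}(f_x,f_y\mid\eta)|\le C\sum_{z,z'\in K}I(x+z-y-z').\]
The sites $\eta(j)$ are distinct, so \eqref{eq:I} implies that
\[A_n-\frac1n\sum_{j=1}^n\phi(\eta,\eta(j))\longrightarrow0\quad\text{in }L^2.\]
Choose a subsequence along which this convergence is almost sure. Along it, $\limsup A_n$ a.s.\ equals $\Lambda(\eta):=\limsup\frac1n\sum_{j=1}^n\phi(\eta,\eta(j))$.

Suppose that two spines $\eta,\tilde\eta$ eventually agree, up to a shift of index. Then they differ, as oriented paths, at only finitely many sites. The walks from $x+K$ miss these sites with probability tending to one as $|x|\to\infty$. Thus $\phi(\eta,x)-\phi(\tilde\eta,x)\to0$, and $\Lambda(\eta)=\Lambda(\tilde\eta)$.

Finally, let $\tilde Y$ be obtained by permuting finitely many increments of $Y$. By transience, all sufficiently late cut times of $Y$ are cut times of $\tilde Y$. So $\LE(Y)$ and $\LE(\tilde Y)$ eventually agree up to a shift. By the Hewitt--Savage zero--one law, $\Lambda(\LE(Y))$ is a.s.\ constant.
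\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:speed}]
By the last two lemmas, $\alpha$ equals a constant $a$ a.s.\ on $\Oc$. We extend this to the whole space by opening a path out of $\Tc$ without disturbing the past.

Call $\xi$ \emph{exposed} if there is a self-avoiding path $o=y_0,\dots,y_m$, with no site visited at a negative time, such that $y_0,\dots,y_{m-1}\in\Tc$ and $y_m\notin\Tc$. Fix one of the countably many possible paths, and work on the event that it has these properties. Redirect $y_{m-1},\dots,y_0$, in this order and with new stacks, so that $y_i$ points to $y_{i+1}$.

These redirections are allowed. Indeed, for $i\ge1$ the site $y_i$ is off the spine by Lemma~\ref{lem:past}. At its turn, the rotors lead from $y_{i+1}$ along the path to $y_m$ and then stay outside $\Tc$, so they never reach $y_i$. The resulting array $\xi'$ lies in $\Oc$ and has spine $\eta$. By Lemma~\ref{lem:redirect} its law is absolutely continuous with respect to $\Pb$, so $\alpha(\xi')=a$ a.s.

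The walk of $\xi'$ also avoids $y_0,\dots,y_{m-1}$ at negative times. For $y_0$ this is \eqref{eq:fresh}, and the other $y_i$ are no longer descendants of the root. The two arrays agree at all remaining sites, so each finite stretch of the past of either, ending at time $0$, is recorded in the other. By \eqref{eq:max}, $\tau_j(\xi)=\tau_j(\xi')$ for all $j$. Hence $\alpha=a$ for almost every exposed array.

Now take a typical $\xi$ and a site $y\notin\Tc$. Follow a self-avoiding path from $y$ to $o$ until it first meets $\{X_n:n\le0\}$, say at $x$. By Lemma~\ref{lem:past} there is a first time $t\le0$ at which the walker visits $x$. No site of the path followed is visited before time $t$, and $y\notin\Tc_t$ by \eqref{eq:tree}. So $T^t\xi$ is exposed. Since $\alpha$ is $T$-invariant, $\alpha=a$ almost surely.

It follows that $a=\E H_1$. The variable $H_1$ is a function of $\eta$ and $X_1=\xi(o,1)$. For every stack law these are independent, with the laws of $\LE(Y)$ and $\mu$. So $a$ does not depend on $\lambda$.

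To see that $a>0$, take $\lambda=\mu^\Z$. With probability at least $c_0$ the walk $X[1,\infty)$ avoids $\eta$. On this event $H_n$ is the length of $\LE(X[0,n])$, which is at least the number of cut times before $n$. Hence $a\ge c_0$.
\end{proof}

\section{Functional CLT without the martingale assumption}\label{sec:CLT}

The Markov property of the stacks plays no part in the proof of Theorem~\ref{thm:main}, so we prove the following extension. It includes, for example, rotor walk with i.i.d.\ random cyclic orders.

\begin{maingeneral}
Let $d\ge5$, let $\mu$ be symmetric, and let $\lambda$ be any stack law with marginal $\mu$. If the law of the array is absolutely continuous with respect to $\Pb$ or $\Pb_\infty$, then the stack walk satisfies \eqref{IP}.
\end{maingeneral}

\subsection{The walk stays close to its spine}
We begin with an estimate for loop-erased random walk.

\begin{lemma}\label{lem:moment}
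For all $j\ge1$, we have $\E|\eta(j)|^4\le Cj^2$.
\end{lemma}

\begin{proof}
Write $\eta=\LE(Y)$. The path $Y$ consists of a (possibly empty) closed loop at $\eta(0)$, the step to $\eta(1)$, a closed loop at $\eta(1)$, and so on. Let $L:=\lceil j^{2/3}\rceil$, and form $\bar Y$ by deleting those loops in this decomposition whose length exceeds $L$. Put
\[g:=\sum_{n>L}\Pb[Y_n=o]\le CL^{-3/2}\le C/j.\]
If $\bar Y[0,t]=\omega$, then $Y$ begins with a path obtained from $\omega$ by inserting at most one loop of length greater than $L$ before each step. A union bound gives
\begin{equation}\label{eq:density}
\Pb[\bar Y[0,t]=\omega]\le(1+g)^t\,\Pb[Y[0,t]=\omega].
\end{equation}

Let $N$ be the least multiple of $2L$ with $N\ge2j/c_0$, and take $t:=N+2L\le Cj$. For $L\le k<L+N$, call step $k$ of $\omega$ \emph{free} if there are no $i\le k<i'$ with $i'-i\le L$ and $\omega_i=\omega_{i'}$. A free step of $\bar Y$ lies in no retained loop, so it is a step of $\eta$. Thus $\bar Y[0,t]$ contains $\eta(j)$ if it has at least $j$ free steps.

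Each of these $N$ steps of $Y$ is free with probability at least $c_0$, and within a residue class modulo $2L$ the events are independent. By Hoeffding's inequality in each class, $Y[0,t]$ has fewer than $j$ free steps with probability at most $2Le^{-cj^{1/3}}$. Since $|\eta(j)|\le Cj$ and $(1+g)^t\le C$, inequality \eqref{eq:density} yields
\[\E|\eta(j)|^4\le C\,\E\max_{k\le t}|Y_k|^4+Cj^4Le^{-cj^{1/3}}\le Cj^2.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:close}
Under $\Pb$,
\[n^{-1/2}\max_{0\le k\le n}\big|X_k-\eta_n(\lfloor a(n-k)\rfloor)\big|\longrightarrow0\quad\text{in probability.}\]
\end{proposition}

\begin{proof}
For $h\le H_k$, let $\zeta_k(h):=\eta_k(H_k-h)$ be the site at height $h$ on the spine at time $k$. The evolution rule of the spine gives
\begin{equation}\label{eq:agree}
\zeta_t(h)=\zeta_k(h)\qquad\text{if }t\le k\text{ and }h\le\min_{t\le i\le k}H_i.
\end{equation}
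Fix $0<\delta<a/100$, let $n\ge1/\delta$, and choose $m=2^\ell\in[4\delta n,8\delta n)$. By Proposition~\ref{prop:speed}, the event
\[E_n:=\{|H_t-at|\le\delta n\text{ for all }|t|\le n\}\]
has probability tending to one.

We apply Kolmogorov's chaining to all the spines at once, using a randomly shifted dyadic grid of heights. Let $\kappa$ be uniform on $\{0,\dots,m-1\}$ and independent of $\xi$. For $0\le i\le\ell$ put
\[M_i:=\max\big\{|\eta_t(2^i)-X_t|:\ |t|\le n,\ H_t\equiv\kappa\bmod2^i\big\},\]
with $\max\varnothing=0$. Given $\xi$, each $t$ satisfies the congruence with probability $2^{-i}$. Stationarity and Lemma~\ref{lem:moment} give $\E M_i^4\le(2n+1)2^{-i}\cdot C4^i$. So $M:=\sum_{i\le\ell}M_i$ satisfies
\begin{equation}\label{eq:M}
\E M\le C(nm)^{1/4}\le C\delta^{1/4}\sqrt n.
\end{equation}

We claim that on $E_n$, for $0\le k\le n$,
\begin{equation}\label{eq:osc}
|\zeta_k(h)-\zeta_k(h')|\le2M\qquad\text{if }-an/2\le h'\le h\le H_k\text{ and }h-h'\le m.
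\end{equation}
Consider an integer $b\in[-an/2-m,H_k]$ with $b\equiv\kappa\bmod2^i$. Since $H_{-n}<b$, there is a last time $t\in[-n,k]$ with $H_t\le b$. Upward steps of $H$ have size one, so $H_t=b$. By \eqref{eq:agree},
\[|\zeta_k(b)-\zeta_k(b-2^i)|=|X_t-\eta_t(2^i)|\le M_i.\]
Let $h_i$ be the largest element of $\kappa+2^i\Z$ not exceeding $h$, and define $h_i'$ likewise. Then $h_0=h$ and $h_i-h_{i+1}\in\{0,2^i\}$, the same holds for $h'$, and $h_\ell-h'_\ell\in\{0,2^\ell\}$. Summing the last display along these two chains proves \eqref{eq:osc}.

Now take $h':=\lfloor ak-\delta n\rfloor$. On $E_n$ we have $h'\le\min_{k\le i\le n}H_i$, so $\zeta_k(h')=\zeta_n(h')$. Both $H_k$ and $H_n-\lfloor a(n-k)\rfloor$ lie in $[h',h'+m]$. Applying \eqref{eq:osc} at times $k$ and $n$ gives
\[\big|X_k-\eta_n(\lfloor a(n-k)\rfloor)\big|\le4M.\]
Since $\delta$ can be arbitrarily small, \eqref{eq:M} completes the proof.
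\end{proof}

\subsection{The forest oriented toward the walker}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\Pb$]
By scaling, it suffices to work on the time interval $[0,1]$. Put
\[\Xc_n(t):=\frac{X_{\lfloor nt\rfloor}}{\sqrt n},\qquad Z_n(t):=\frac{\eta(\lfloor a(n-\lfloor nt\rfloor)\rfloor)-\eta(\lfloor an\rfloor)}{\sqrt n}.\]
Proposition~\ref{prop:close} implies that
\begin{equation}\label{eq:XZ}
\|\Xc_n-Z_n\circ T^n\|_\infty\longrightarrow0\quad\text{in probability.}
\end{equation}
The law of $Z_n$ is the same for all stack laws with marginal $\mu$. For $\lambda=\mu^\Z$, Donsker's theorem and \eqref{eq:XZ} give $Z_n\Rightarrow B$. Using \eqref{eq:XZ} again, we get $\Xc_n\Rightarrow B$ under $\Pb$ for every $\lambda$.

To allow a probability density $\varphi$ with respect to $\Pb$, we adapt an argument of Eagleson~\cite{Eag76}. Let $F$ be a bounded Lipschitz function on $D_{\R^d}[0,1]$. We have $\|\Xc_n\circ T^k-\Xc_n\|_\infty\le Ck/\sqrt n$. So for fixed $k$, replacing $\varphi$ by $\varphi\circ T^k$ changes $\E[\varphi F(\Xc_n)]$ by $o(1)$. By the $L^1$ ergodic theorem we may therefore assume that $\varphi$ is $T$-invariant. Then \eqref{eq:XZ} gives
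\[\E[\varphi F(\Xc_n)]=\E[\psi(\eta)F(Z_n)]+o(1),\qquad\psi(\eta):=\E[\varphi\mid\eta].\]
For this fixed function $\psi$, the expectation on the right involves only the law of $\eta$. We may thus evaluate it with $\lambda=\mu^\Z$, where it equals $\E[\psi(\eta)F(\Xc_n\circ T^{-n})]+o(1)$.

The two-sided sequence of increments is now i.i.d., and $\Xc_n\circ T^{-n}$ is built from the $n$ increments before time zero. Approximate in $L^1$ the conditional mean of $\psi(\eta)$ given all the increments by a bounded function of finitely many of them. Those finitely many increments affect $\Xc_n\circ T^{-n}$ by $O(n^{-1/2})$. Donsker's theorem therefore gives the limit $\E[\psi(\eta)]\,\E F(B)=\E F(B)$.
\end{proof}

\subsection{The forest oriented toward infinity}
Under $\Pb_\infty$ there is no spine, so we will attach one that the walker never notices. Let $\beta_y$ be the path of initial rotors from $y$ to infinity, and let $R:=\{X_n:n\ge0\}$. The next proof adapts to stacks the fact that rotor routing to a sink permutes the spanning trees~\cite{PDDK,HLM08}.

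\begin{lemma}\label{lem:miss}
For every $y$, we have $\Pb_\infty[R\cap\beta_y\ne\varnothing]\le I(y)$.
\end{lemma}

\begin{proof}
The event is an increasing union of cylinder events. By (W2), it suffices to prove the bound in a box $W\ni o,y$, with the walk and $\beta_y$ stopped on leaving $W$. Here the stacks in $W$ are independent samples of $\lambda$, conditioned on the rotors having no cycle.

Condition on the path $\beta:=\beta_y\cap W$. The stacks in $W':=W\setminus\beta$ then have law $\lambda^{W'}$ conditioned on the event $\mathcal A$ that the rotors have no cycle in $W'$. Run the walk until it is outside $W'$. This happens a.s., since each stack contains every symbol infinitely often. Let $\Psi$ shift each stack by the number of departures from its site.

By \eqref{Exit}, $\Psi$ maps $\mathcal A$ into $\mathcal A$. It is injective there: if two arrays have the same image, both trajectories are recorded in that image, and Lemma~\ref{lem:compare} shows that their departure counts agree. On each of the countably many events that specify the trajectory, $\Psi$ is a fixed product of shifts and so preserves $\lambda^{W'}$. Hence $\Psi$ preserves the conditional law.

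The final rotors lead from $o$ to the site where the walker stopped. So the walker stops on $\beta$ with the same probability that the initial rotors lead from $o$ to $\beta$. Averaged over $\beta$, this is at most $I(y)$ by Wilson's method.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\Pb_\infty$]
By Lemma~\ref{lem:miss} and \eqref{eq:I}, there is a.s.\ a site $y$ with $R\cap\beta_y=\varnothing$. Choose a path $y=y_0,\dots,y_m=x$ that meets $R$ only in its last site, and let $t$ be the time of the first visit to $x$. Partition the probability space into countably many events, on each of which $(y_0,\dots,y_m)$ and $(X_0,\dots,X_t)$ are fixed. On one such event, modify the array in three stages.

\begin{itemize}
\item Reverse $\beta_y$, give $y$ an independent rotor of law $\mu$, and resample the stacks on $\beta_y$ given their new rotors. Applied to an unconditioned sample of $\Pb_\infty$, this operation produces an array with law $\Pb$ as seen from $y$.
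\item For $i=0,\dots,m-1$, redirect the root $y_i$ toward $y_{i+1}$ and move the root there. The root is now $x$, and the spine lies in $\beta_y\cup\{y_0,\dots,y_m\}$.
\item Shift the stack at each $w\in\{X_0,\dots,X_{t-1}\}$ by $u_t(w)$, treating the sites in decreasing order of their last visits before $t$. Each shift is an allowed redirection, because $w$ is off the spine and its new rotor leads to $x$ through sites already treated.
\end{itemize}

By Lemmas~\ref{lem:redirect} and~\ref{lem:invertible}, the conditional law of the final array, seen from $x$, is absolutely continuous with respect to $\Pb$. On $R$ its stacks are those of the original walk at time $t$, so its stack walk is $(X_{t+n}-x)_{n\ge0}$. The case already proved gives \eqref{IP} conditionally on each event of the partition. Summing over the partition finishes the proof.
\end{proof}

\section{Quenched functional CLT without ellipticity}\label{sec:mart}

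We return to the RWLM, now in any dimension $d\ge3$. Dimensions three and four require a variance bound for the oriented forest.

\begin{lemma}\label{lem:var}
Let $d\ge3$, fix $s\in S$, and put $J_x:=\one\{\rho(x)=s\}$. There are constants $b,C$ such that, for all finitely supported $h:\Z^d\to\R$,
\[\E_\pi\Big(\sum_xh(x)(J_x-b)\Big)^2\le C\sum_xh(x)^2.\]
\end{lemma}

\begin{proof}
Let $D(x):=G(x)-G(x+s)$. Its Fourier transform is $O(1/|k|)$ on $[-\pi,\pi]^d$, so $D\in\ell^2(\Z^d)$.

In a wired box $W$, delete the row and column of $o$ from the weighted Laplacian. At $x,y\in W$ the inverse of this matrix is
\[G^o(x,y)=G_W(x,y)-G_W(x,o)-G_W(o,y)+G_W(o,o),\]
where $G_W$ is the Green function of the $\mu$-walk killed outside $W$. By the matrix-tree theorem, requiring $\rho(x)=s$ amounts to replacing row $x$ by $\mu(s)(\delta_x-\delta_{x+s})$. So for distinct $x_1,\dots,x_k\ne o$, the probability that all their rotors equal $s$ is
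\[\det\big[\mu(s)\big(G^o(x_i,x_j)-G^o(x_i+s,x_j)\big)\big]_{i,j\le k}.\]
Let $W\uparrow\Z^d$ and use (W2). For distinct $x,y\ne o$ we obtain
\begin{align*}
\E_\pi J_x&=\mu(s)\big(D(o)-D(x)\big),\\
\operatorname{Cov}(J_x,J_y)&=-\mu(s)^2\big(D(x-y)-D(x)\big)\big(D(y-x)-D(y)\big).
\end{align*}
Also, $J_o$ is independent of the other indicators.

Take $b:=\mu(s)D(o)$. The mean of the sum in the lemma is then at most $C\|h\|_2$ in absolute value. Expand the covariance into four products. By Cauchy--Schwarz, the absolute value of each, summed against $|h(x)h(y)|$, is at most $\|D\|_2^2\|h\|_2^2$. The diagonal terms contribute at most $\|h\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mart}]
We use the notation of \S\ref{sec:plane}. By \cite[Theorem~1.1]{CGLL}, $\widehat\rho_n:=\rho_n(X_n+\cdot)$ is a stationary Markov chain. Let $\mathcal I$ be its invariant $\sigma$-field. As for any stationary Markov chain, each bounded $\mathcal I$-measurable variable has the form $F(\widehat\rho_0)$, where $F(\widehat\rho_1)=F(\widehat\rho_0)$ a.s.

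The frequency of $u$ in $(U_n)$ converges a.s.\ to $\nu(u):=\Pb[U_0=u\mid\mathcal I]$, which is a function of $\rho_0$. By the martingale CLT, for $\pi$-almost every $\rho_0$ the walk scales to Brownian motion with covariance $\Gamma(\rho_0):=\sum_u\nu(u)\Gamma_u$. We must show that $\Gamma(\rho_0)=\Gamma$ a.s.

Suppose that $d\ge5$. The annealed limit is the mixture of these Brownian motions, and by Theorem~\ref{thm:main} it is $B$. Comparing quadratic variations gives $\Gamma(\rho_0)=\Gamma$ a.s.

Suppose that $d\in\{3,4\}$. Fix $s\in S$, a bounded invariant $F$ as above, and a smooth compactly supported $\chi:\R^d\to\R$ equal to $1$ near the origin. Put $\Phi_r(\rho):=\sum_x\chi(x/r)J_x(\rho)$. For large $r$,
\begin{equation}\label{eq:Phi}
\E\big[\Phi_r(\widehat\rho_1)-\Phi_r(\widehat\rho_0)\mid\rho_0\big]=p(U_0,s)-\one\{U_0=s\}+\sum_xh_{r,U_0}(x)J_x(\rho_0),
\end{equation}
where
\[h_{r,u}(x):=\sum_vp(u,v)\,\chi\big((x-v)/r\big)-\chi(x/r).\]
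The function $h_{r,u}$ sums to zero and is supported on $O(r^d)$ sites. By \eqref{Mtgl} and Taylor's theorem, it is uniformly $O(r^{-2})$. Since $d\le4$, it is bounded in $\ell^2$ and tends weakly to zero there.

Bounded linear maps preserve weak convergence. So Lemma~\ref{lem:var} shows that $\sum_xh_{r,u}(x)J_x=\sum_xh_{r,u}(x)(J_x-b)$ tends weakly to zero in $L^2(\pi)$, for each $u$.

Multiply \eqref{eq:Phi} by $F(\rho_0)$ and take expectations. The left side vanishes, by stationarity and the invariance of $F$. Letting $r\to\infty$ gives
\[\E\big[F(\rho_0)\big(p(U_0,s)-\one\{U_0=s\}\big)\big]=0.\]
As $F$ and $s$ are arbitrary, $\nu p=\nu$ a.s. By \eqref{Irr}, $\nu=\mu$, and so $\Gamma(\rho_0)=\Gamma$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Three cases are left open by our arguments.

\subsection{} Theorem~\ref{thm:main} needs some restriction on the dimension. On $\Z$, a rotor walk whose other rotors all point toward the origin moves at speed one. In dimensions three and four the forest is connected, so the event $\Oc$ is null and our proof does not apply.

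\begin{problem}
Does the rotor walk started from $\pi$ or $\pi_\infty$ satisfy \eqref{IP} when $d\in\{3,4\}$?
\end{problem}

\subsection{} We have not proved a quenched result without \eqref{Mtgl}. Such a result is impossible for rotor walk, but may hold when the updates are sufficiently random.

\begin{problem}
Let $d\ge5$, and let $p$ be elliptic and satisfy \eqref{Sym}. Does \eqref{IP} hold for $\pi$-almost every initial configuration?
\end{problem}

\subsection{} With independent initial rotors in $d\ge3$, we do not know the law of the loop erasure of the trajectory. It would be interesting to decide whether the limit is still Brownian, and whether its covariance then depends on more than $\mu$.

\end{document}
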